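# Batch codes and PIR codes below the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $k\ge3$, linear $k$-PIR codes with $n$ message bits need redundancy $\Omega(\sqrt n)$, and systematic linear $k$-batch codes need $\Omega(\sqrt{nk})$. No nonlinear code was known to do better. We construct systematic binary $k$-batch codes with redundancy $k^2n^{o(1)}$ for every $k$. Thus both lower bounds fail without linearity, and the optimal redundancy is $n^{o(1)}$ exactly when $k=n^{o(1)}$. This also disproves a conjecture of Hollmann and Luhaäär. Separately, we improve the best known exponents for linear PIR codes and linear batch codes.

## 1. Introduction

Consider an encoder $\{0,1\}^n\to\{0,1\}^{n+r}$. Its *redundancy* is $r$. A set of codeword positions is a *recovery set* for $i$ if the bits in those positions determine $x_i$ for every message $x$. The encoder is a **$k$-batch code** if every list of $k$ requests, with repetitions allowed, has pairwise disjoint recovery sets. It is a **$k$-PIR code** if this holds whenever the $k$ requests are equal. These notions come from [IKOS] and [FVY].

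Write $r_P(n,k)\le r_B(n,k)$ for the minimum redundancies, and $r_P^{\rm lin}, r_B^{\rm lin}$ for the minima over linear encoders. The central problem is to determine their growth, particularly for $k=n^\alpha$. Asi and Yaakobi [AY] studied this problem for linear codes.

### Previous results

A $k$-PIR code has minimum distance at least $k$, so $r_P(n,k)\ge k-1$. Stronger lower bounds are known for linear codes with $k\ge3$:

- Rao and Vardy [RV] and Wootters [W] proved $r_P^{\rm lin}=\Omega(\sqrt n)$.
- Li and Wootters [LW2] proved $\Omega(\sqrt{nk})$ for systematic linear batch codes.

The best known constructions are linear.

- **PIR codes.** Redundancy $O(k\sqrt n)$ is achievable [FVY, AY]. Over large alphabets, lifted multiplicity codes give $O(k^{0.585}\sqrt n)$ for a range of $k\le\sqrt n$ [LW1]. Binary wedge-lifted codes give $O(n^{0.702})$ at $k=n^{1/4}$ [HKLW].
- **Batch codes.** Improving on [AY], Polyanskii and Vorobyev [PV] obtained $\widetilde O(k^{3/2}\sqrt n)$ for $k<n^{1/3}$. From about $k=n^{0.27}$ onward, the constructions of [PPV, HPPVY] are better, with exponents above $0.9$.

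Hollmann and Luhaäär [HL] noted that no nonlinear PIR code was known to beat linear codes. They conjectured that $r_P(n,3)=r_P^{\rm lin}(n,3)$ for every $n$.

### New results

**Theorem 1.** For every $\varepsilon>0$ and all $n,k\ge1$, there is a systematic binary $k$-batch code with redundancy $O_\varepsilon(k^2n^\varepsilon)$. Hence
$$k-1\le r_P(n,k)\le r_B(n,k)\le k^2n^{o(1)}.$$

For $k=n^\alpha$, the optimal redundancy exponent therefore lies between $\alpha$ and $2\alpha$. These codes beat every linear PIR code when $0<\alpha<1/4$, and every systematic linear batch code when $0<\alpha<1/3$. Some exponents of $n$ for batch codes are:

| $k$ | Previous upper bound | Systematic linear lower bound | Theorem 1 |
|---|---|---|---|
| fixed, at least 3 | $0.5$ | $0.5$ | $0$ |
| $n^{1/10}$ | $0.65$ | $0.55$ | $0.2$ |
| $n^{1/4}$ | $0.875$ | $0.625$ | $0.5$ |

For fixed $k$ there is a short explicit construction, which already disproves the conjecture of [HL].

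**Theorem 2.** For fixed $k$, $\ r_B(n,k)\le\exp\big(O_k(\sqrt{\log n\log\log n})\big)$.

The factor $k^2$ is optimal in a natural class. Call a systematic $k$-PIR code *dedicated* if its redundant bits form $k$ fixed groups, and the $a$-th recovery set of every message bit uses redundant bits only from group $a$.

**Theorem 3.** For $2\le k\le n$, the minimum redundancy of a dedicated $k$-PIR code lies between $(k-1)^2/2$ and $k^2n^{o(1)}$.

Nonlinear codes suffice for load balancing, but the emulation of PIR protocols in [FVY] needs linearity. A separate argument improves the linear bounds too.

**Theorem 4.** For every $\varepsilon>0$ and $k\le\sqrt n$,
$$r_P^{\rm lin}(n,k)=O_\varepsilon\big((\sqrt{nk}+k^2)k^\varepsilon\big),\qquad r_B^{\rm lin}(n,k)=O_\varepsilon\big(k\,n^{1/2+\varepsilon}\big).$$

For $k\le n^{1/3}$, this lowers the exponent of $k$ from $0.585$ to $1/2$ for PIR codes, now over the binary alphabet. For batch codes it lowers the exponent from $3/2$ to $1$.

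We do not determine the exact exponent for unrestricted codes. Whether redundancy $k\,n^{o(1)}$ is possible remains open.

**Sources of ideas.** Lemma 5 is the Frankl–Wilson construction [FW], used across different characteristics as by Alon [A] and Lubetzky and Stav [LS]. Decoding with a low-rank matrix comes from index coding [BBJK]. Lemma 7 is the Reed–Muller batch code of [IKOS]. Theorem 4 combines that code with the array construction of [AY] and random sparsification in the spirit of [PV].

Logarithms are to base two, and $[n]=\{1,\dots,n\}$.

## 2. Tools, and the proof of Theorem 2

**Lemma 5.** Fix $L$. For every large $b$, there is an $L$-colouring $\chi_0$ of the pairs of distinct elements of a $b$-element set with the following property. Each colour $c$ has a prime $p_c$ and a $b\times b$ matrix $M_c$ over $\mathbb F_{p_c}$ such that:

1. all diagonal entries of $M_c$ are $1$;
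2. if $e\ne e'$ and $M_c(e,e')\ne0$, then $\chi_0(e,e')=c$;
3. both $p_c$ and $\operatorname{rank}M_c$ are at most $\exp(O_L(\sqrt{\log b\log\log b}))$.

*Proof.* Let $\ell$ be least with $\ell^\ell\ge b$, so $\ell=O(\log b/\log\log b)$. Identify the elements with distinct strings in $[\ell]^\ell$. Take the $L$ smallest primes exceeding $\sqrt\ell$. By Bertrand's postulate they are $O_L(\sqrt\ell)$. Using Hamming distance, put
$$M_c(e,e')=1-\operatorname{dist}(e,e')^{p_c-1}\pmod{p_c}.$$
This entry is $1$ if $p_c$ divides the distance, and $0$ otherwise. A nonzero distance is at most $\ell$, so at most one of our primes divides it. Give the pair the colour of that prime, or an arbitrary colour if there is none.

The distance matrix is a sum of $\ell$ matrices of rank at most $\ell$. Rank is submultiplicative under entrywise products, so $\operatorname{rank}M_c\le1+\ell^{2(p_c-1)}$. ∎

For a fixed matrix $M$ over $\mathbb F_p$, a vector $My$ can be stored in $(\operatorname{rank}M)\lceil\log p\rceil$ bits, by recording its coordinates in a basis of the column space.

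**Lemma 6.** Any $h$ distinct elements of $[n]$ have distinct residues modulo some positive integer $v=O(h^2\log n)$.

*Proof.* The product of their pairwise differences is nonzero and has absolute value at most $n^{h^2}$. Since $\operatorname{lcm}(1,\dots,V)=2^{\Omega(V)}$, some $v=O(h^2\log n)$ does not divide this product. ∎

**Proof of Theorem 2.** Apply Lemma 5 to $[n]$ with $L=k$. For every residue class $S$ of every modulus up to the bound of Lemma 6 with $h=k$, and every $c\in[k]$, store the record $M_c(x\cdot1_S)$. Here message bits are viewed as elements $0,1$ of $\mathbb F_{p_c}$. The total size is as claimed.

Given requests $i_1,\dots,i_k$, choose a modulus separating their distinct values. Request $c$ takes the class $S\ni i_c$. It reads the record for $(S,c)$ and the bits
$$\{x_j:\ j\in S\setminus\{i_c\},\ \chi_0(i_c,j)=c\}.$$
Entry $i_c$ of the stored vector then determines $x_{i_c}$.

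Different requests read different records. Requests for different bits read message bits from different classes. Requests for the same bit use different colours. So the recovery sets are disjoint. ∎

This proof uses $k$ primes, and its rank bound is trivial once $k\ge\log n$. Theorem 1 will use only a constant number of primes. It needs one more standard tool.

**Lemma 7.** For $\eta>0$ and $B\ge1$, there are a field $\mathbb K$ of characteristic two and an $\mathbb F_2$-linear map $\mathcal E:\{0,1\}^B\to\mathbb K^D$ with $D\log|\mathbb K|=O_\eta(B^{1+\eta})$, such that every message bit has at least $B|\mathbb K|$ disjoint recovery sets, each of size less than $|\mathbb K|$. Written in binary, $\mathcal E$ is a $B$-batch code.

*Proof.* Fix a large integer $v=v(\eta)$. Choose $|\mathbb K|=O_v(B^{1/(v-2)})$, large in terms of $v$, with $|\mathbb K|^{v-2}\ge B$. Evaluate the $v$-variate polynomials of degree at most $|\mathbb K|-2$ on $\mathbb K^v$. This code has length $D=|\mathbb K|^v$ and dimension $\binom{|\mathbb K|-2+v}{v}\ge B$. Place the message, padded with zeros, on an information set.

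At least $|\mathbb K|^{v-1}\ge B|\mathbb K|$ lines pass through each point. With that point removed, they are disjoint recovery sets for it, by interpolation. Any $B$ requests can be served greedily, because fewer than $B|\mathbb K|$ positions are ever in use. ∎

## 3. Setup for Theorem 1

We will write each requested bit as a sum of a constant number of parities. Each parity that requires message bits has one of a constant number of *types*, and is retrieved by reading inside a set called its *territory*. Territories of the same type are disjoint, and Lemma 5 separates different types. The main work is to draw all territories from a fixed family of about $k^2$ sets.

For $k>n$, replication proves Theorem 1, so assume $k\le n$. Fix an integer $C\ge2$ and put
$$t=C^2,\qquad g=2t^2,\qquad m=g^2,\qquad d=m^2.$$
A *constant* may depend on $C$. The implied constants in the exponents of $b^{O(1)}$, $b^{O(C)}$ and $n^{O(1/C)}$ below are absolute.

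Pad the message with zeros, which need not be stored. At the cost of a constant factor in $n$, we may assume $n=s^d$, where $s$ is a sufficiently large power of two. Put
$$q=s^g,\qquad b=n^{1/t},\qquad Q=q^{2m}=n^{2/g}=b^{1/t}. \tag{1}$$
Let $F=\mathbb F_q$ and fix $\Sigma\subset F$ of size $s$. Index the message bits by $X=\Sigma^d$.

Divide the $d$ digits of an index into $t$ consecutive equal *windows*. Each window has $b$ possible contents. Let $[i]_\tau$ be the set of indices agreeing with $i$ in the first $\tau$ windows, so $[i]_0=X$.

A *type* is an element of $[t]^2$. A *colour* is a vector $\mathbf c=(c_0,\dots,c_C)$ of types. Apply Lemma 5 to the $b$ window contents, with this constant number of colours.

For $i\ne j$, let $\sigma(i,j)$ be the first window in which they differ. Let $\chi(i,j)$ be the $\chi_0$-colour of their contents in that window. For $E\subseteq[t]$, define
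$$N_{\mathbf c,E}(i)=\{j\ne i:\ \chi(i,j)=\mathbf c,\ \sigma(i,j)\notin E\}.$$

**Lemma 8 (retrieving a parity).** For every $S\subseteq X$, $0\le\tau\le t$, colour $\mathbf c$ and $E\subseteq[t]$, there is a function $\operatorname{Rec}(S,\tau,\mathbf c,E)$ of the message, at most $b^{|E|+1}$ bits long, with the following property. For every $i$, the parity of $x$ on $S\cap[i]_\tau$ is determined by this record and the message bits in $S\cap N_{\mathbf c,E}(i)$. If $\tau=0$, the record alone suffices.

*Proof.* For $\tau=0$, store the parity itself. Otherwise, for each sequence $\nu$ of $\tau$ window contents, let $y_\nu\in\{0,1\}$ be the parity of $x$ on the indices in $S$ that begin with $\nu$. Regard $y$ as a vector over $\mathbb F_{p_{\mathbf c}}$. Store $Ay$, where
$$A=A_1\otimes\cdots\otimes A_\tau,\qquad A_\sigma=\begin{cases}I&\sigma\in E,\\ M_{\mathbf c}&\sigma\notin E.\end{cases}$$
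This takes at most $b^{|E|+o(1)}$ bits.

Let $\nu$ be the prefix of $i$. We have $A(\nu,\nu)=1$. Suppose $\nu'\ne\nu$ and $A(\nu,\nu')\ne0$. Then the first window where they differ lies outside $E$, and their contents there have colour $\mathbf c$. So every index beginning with $\nu'$ lies in $N_{\mathbf c,E}(i)$, and the decoder can compute $y_{\nu'}$. Subtracting these contributions from $(Ay)_\nu$ gives $y_\nu$. ∎

## 4. Many requests for one bit

An *expansion of $i$* is an identity of functions on $X$,
$$1_{\{i\}}=\sum\pm1_{U\cap[i]_\tau},$$
with at most a constant number of terms. Each term has a *territory* $U$ and a *depth* $\tau$. It either carries a type, or is untyped and has depth zero.

A *cell* is a set $T\subseteq X$ together with an integer *capacity* $1\le\kappa(T)\le n^2$. A *weight* is a function $w:X\to\mathbb Z_{\ge0}$, and $w(T)$ denotes its sum over $T$.

The next proposition serves $\mu$ requests for one bit while leaving room for other requests, whose multiplicities are given by $w$.

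**Proposition 9.** For each $1\le\mu\le n$, there are a family $\mathcal U_\mu$ of sets and a family $\mathcal T_\mu$ of cells with
$$|\mathcal U_\mu|\le\mu^2b^{O(1)},\qquad \sum_{T\in\mathcal T_\mu}\kappa(T)^2\le\mu^2b^{O(1)},$$
and with the following property. For every $i\in X$ and every weight with $w(X)\le\mu b$, there are $\mu$ expansions of $i$ with territories in $\mathcal U_\mu$, and a subfamily $\mathcal P_c\subseteq\mathcal T_\mu$ for each type $c$, such that:

- **(a)** the cells in $\mathcal P_c$ cover the support of $w$, and each satisfies $w(T)\le\kappa(T)$;
- **(b)** the cells in $\mathcal P_c$ and the territories of all type-$c$ terms in all $\mu$ expansions are pairwise disjoint.

*Proof.* Let $u$ be least with $q^u\ge\mu b^2$. By (1),
$$q^u\le\mu b^3\le n^2,\qquad s^u\le Q,$$
and $u$ is bounded by a constant. We build an expansion for each *user*
$$a=(\beta,\alpha)\in F^m\times F^u,$$
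and later keep $\mu$ users. The vector $\beta$ is the *seed*. Its entries are indexed modulo $m$.

**Step 1: expanding with a changing seed.** For a variable index $j$, write $\Delta=j-i\in F^d$, and define the indicators
$$\delta_z=1[\Delta_1=\dots=\Delta_z=0],\qquad H_\beta(y,z)=1\Big[\sum_{e=y}^z\beta_e\Delta_e=0\Big].$$
For $z\ge1$ and $z'=\max(z-m,0)$,
$$\delta_z=\delta_{z'}H_\beta(z'+1,z)-\sum_{y=z'+1}^{z}\delta_{y-1}\,1[\Delta_y\ne0]\,H_\beta(y,z). \tag{2}$$
To see this, split the support of the first summand according to the first nonzero digit among $\Delta_{z'+1},\dots,\Delta_z$, if there is one.

Start from $1_{\{i\}}=\delta_d$. Repeatedly apply (2) to the factor $\delta_z$ of each term, using that term's current seed.

- In the first summand, leave the seed unchanged.
- In the summand indexed by $y$, say that a *pivot* occurs at $y$. If it is the $\ell$-th pivot on this branch, swap $\beta_y$ with $\alpha_\ell$ before continuing.

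A branch stops when $z=0$ or when it has made $u$ pivots. Call it *complete* if it has made $u$ pivots. The branching tree has bounded size and does not depend on $a$ or $i$. We obtain
$$1_{\{i\}}=\sum_\pi\pm\,\delta_{z(\pi)}1_{W(a,\pi)}, \tag{3}$$
where $W(a,\pi)$ is defined by the conditions collected along branch $\pi$. Every incomplete branch has $z(\pi)=0$.

A branch has at most $u$ pivots and at most $d/m=m$ other steps. Given $(a,\pi)$, the set $W(a,\pi)$ therefore depends on $i$ only through at most $u+m$ field elements $\sum\beta_ei_e$ and at most $u$ pivot digits. As $i$ varies, it has at most
$$q^{u+m}s^u\le\mu b^{O(1)} \tag{4}$$
possible values.

**Step 2: identifying the user from one point.** For a complete branch $\pi$, let $(\beta^*,\alpha^*)$ be the result of all its swaps. Define its *tag* and *label* by
$$\gamma(a,\pi)=(\pi,\beta^*),\qquad \lambda(a,\pi)=(\alpha_u^*,\dots,\alpha_1^*).$$
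For fixed $\pi$, the map $a\mapsto(\beta^*,\lambda)$ permutes coordinates, so it is a bijection of $F^{m+u}$. The number of tags is at most a constant times $q^m$, hence at most $Q$.

For each tag $\gamma=(\pi,\beta^*)$, we define a map $\Lambda_\gamma:X\to F^u$ that undoes the swaps. Suppose the $\ell$-th pivot of $\pi$ imposes $H_\beta(y_\ell,z_\ell)$. Put $\widehat\Delta_y=\Delta_y$ when $\Delta_y\neq0$, and $\widehat\Delta_y=1$ otherwise. Start with $\beta=\beta^*$. For $\ell=u,\dots,1$, output the unique $\xi\in F$ satisfying
$$\xi\,\widehat\Delta_{y_\ell}+\sum_{e=y_\ell+1}^{z_\ell}\beta_e\Delta_e=0, \tag{5}$$
and then overwrite $\beta_{y_\ell}$ with $\xi$.

The interval $[y_\ell,z_\ell]$ has at most $m$ positions, so the sum in (5) does not involve the seed entry swapped at this pivot. Suppose $j\in W(a,\pi)$ and $\beta$ is the seed just after pivot $\ell$. Then (5) returns the entry that the pivot removed, namely $\alpha^*_\ell$. Overwriting restores the seed just before that pivot. By downward induction,
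$$\Lambda_{\gamma(a,\pi)}(j)=\lambda(a,\pi)\qquad\text{for all }j\in W(a,\pi). \tag{6}$$

For $\theta\in F^v$ with $0\le v\le u$, let
$$X_{\gamma,\theta}=\{j:\Lambda_\gamma(j)\text{ begins with }\theta\}.$$
The pair $(\gamma,\theta)$ determines the seeds in the first $v$ equations (5). These equations depend on $i$ only through $v$ field elements and $v$ digits. Hence, for fixed $v$, the number of possible sets $X_{\gamma,\theta}$ over all $i,\gamma,\theta$ is at most
$$Q\cdot q^v\cdot q^vs^v\le Q^2q^{2v}. \tag{7}$$

**Step 3: reducing to a constant number of types.** Identify the tags with distinct elements of $\mathbb F_Q$, and fix an ordering of this field. Since $b=Q^t$, we may identify window contents with polynomials over $\mathbb F_Q$ of degree less than $t$. Let $f_\sigma$ be the polynomial in window $\sigma$ of $j$ minus the polynomial in window $\sigma$ of $i$.

For a type $c=(\sigma,\rho)$, let $\Gamma_c(j)$ be the $\rho$-th distinct root of $f_\sigma$ in $\mathbb F_Q$. Leave it undefined if $f_\sigma=0$ or there is no such root.

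Consider a complete branch in (3), with tag $\gamma$. Let $\tau$ be the number of whole windows among the first $z(\pi)$ digits. Then $\delta_{z(\pi)}=1_{[i]_\tau}1_Y$, where $Y$ prescribes less than one window of digits. Put
$$G_\sigma=\{j:f_{\sigma'}(\gamma)=0\text{ for all }\sigma<\sigma'\le\tau\}.$$
Splitting $G_0$ according to the first window that differs from $i$ gives
$$1_{[i]_\tau}=1_{G_0}-\sum_{\sigma=1}^{\tau}\sum_{\rho=1}^{t}1_{[i]_{\sigma-1}}\,1[\Gamma_{(\sigma,\rho)}=\gamma]\,1_{G_\sigma}. \tag{8}$$

Substitute (8) into (3). The term indexed by $c=(\sigma,\rho)$ receives type $c$, depth $\sigma-1$, and territory
$$W(a,\pi)\cap Y\cap G_\sigma\cap\{\Gamma_c=\gamma\}.$$
The terms coming from $G_0$ or from incomplete branches are untyped and have depth zero. This is the expansion of user $a$.

Given $(a,\pi,c)$, each of $Y$, $G_\sigma$ and $\{\Gamma_c=\gamma\}$ has at most $b$ possible values as $i$ varies. The same holds for $G_0$. Together with (4), this shows:
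$$\text{each user has at most }\mu b^{O(1)}\text{ possible territories.} \tag{9}$$
There are $q^{m+u}\le\mu b^{O(1)}$ users. So the family $\mathcal U_\mu$ of all possible territories has the required size.

Every point $j$ in the type-$c$ territory of $(a,\pi)$ satisfies
$$\Gamma_c(j)=\gamma(a,\pi),\qquad \Lambda_{\Gamma_c(j)}(j)=\lambda(a,\pi). \tag{10}$$
The tag and label determine $(a,\pi)$. Thus the territories of each fixed type are pairwise disjoint.

**Step 4: making room for $w$.** We use a stopping-time argument of Calderón–Zygmund type. Fix a tag $\gamma$. Call $\theta\in F^v$ *crowded* if $w(X_{\gamma,\theta})\ge q^{u-v}$. Let $\Theta_\gamma$ consist of the crowded strings that have no crowded proper prefix. The empty string is not crowded, since $w(X)\le q^u/b$.

The sets $X_{\gamma,\theta}$ with $\theta\in\Theta_\gamma$ are disjoint. They cover the support of $w$, because $\Lambda_\gamma(j)$ is crowded whenever $w(j)\ge1$. Each has weight less than $q^{u-|\theta|+1}$, because its parent string is not crowded. The number of labels with a prefix in $\Theta_\gamma$ is
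$$\sum_{\theta\in\Theta_\gamma}q^{u-|\theta|}\le w(X)\le q^u/b.$$

Discard user $a$ if, for some complete $\pi$, its label $\lambda(a,\pi)$ has a prefix in $\Theta_{\gamma(a,\pi)}$. By the bijection in Step 2, each $\pi$ discards at most a $1/b$ fraction of users. The number of branches is bounded, so at least half the users remain. Keep $\mu$ of them.

Now fix a type $c=(\sigma,\rho)$. For each window content $e$, let $Z_e$ be the set of indices with content $e$ in window $\sigma$. On $Z_e$, the function $\Gamma_c$ is constant or undefined. Let $\gamma_e$ be its value if that value is a tag, and an arbitrary tag otherwise. Let $\mathcal P_c$ consist of the nonempty sets
$$Z_e\cap X_{\gamma_e,\theta}\qquad(\theta\in\Theta_{\gamma_e}),$$
with capacities $q^{u-|\theta|+1}$.

These cells are disjoint and satisfy (a). If one of them met the type-$c$ territory of $(a,\pi)$, then (10) would show that $a$ had been discarded. This proves (b).

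Finally, let $\mathcal T_\mu$ consist of all cells that can arise, over all $i$ and $w$. By (7),
$$\sum_{T\in\mathcal T_\mu}\kappa(T)^2\le tb\sum_{v=1}^uQ^2q^{2v}q^{2(u-v+1)}\le\mu^2b^{O(1)}.\qquad∎$$

## 5. Separating the most requested bits

**Proposition 10.** For integers $1\le\mu\le\kappa\le n^2$, there is a family $\mathcal H_{\kappa,\mu}$ of at most $(\kappa/\mu)^2b$ subsets of $X$ with the following property. Whenever $w(X)\le\kappa$ and $\max w\le\mu$, the set $X$ can be partitioned into members of this family, each having weight at most $\mu b$ and containing at most one point of weight exactly $\mu$.

*Proof.* Let $R=\lceil\kappa/\mu\rceil$. Choose independent uniformly random functions $\phi_1,\dots,\phi_R:X\to[R]$. For $v\in[R]^R$, put
$$A_v(j)=|\{\ell:\phi_\ell(j)=v_\ell\}|,\qquad Z_v=\sum_{j\in X}\max(A_v(j)-\log n,\,0).$$
We have $\mathbb E\,2^{A_v(j)}=(1+1/R)^R<3$. Independence over $j$ gives
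$$\mathbb E\,2^{Z_v}\le(1+3/n)^n<32.$$
By Markov's inequality and a union bound, we can fix the functions so that $Z_v\le R\log R+5$ for every $v$.

Given $w$, let $v_\ell$ index a heaviest fibre of $\phi_\ell$. Then
$$\sum_\ell w(\phi_\ell^{-1}(v_\ell))=\sum_jw(j)A_v(j)\le\kappa\log n+\mu Z_v=O(\mu R\log n).$$
So for some $\ell$, every fibre of $\phi_\ell$ has weight $O(\mu\log n)\le\mu b$. Each such fibre contains $O(\log n)$ points of weight $\mu$.

Identify $X$ with $[n]$. By Lemma 6, we can split each fibre into residue classes of some modulus $O(\log^3n)$ so that these points are separated. The number of possible parts is $O(R^2\log^6n)\le(\kappa/\mu)^2b$. ∎

## 6. Proof of Theorem 1

Fix the families in Propositions 9 and 10 once and for all. We first describe how requests are served, and then count the records that must be stored.

Put $K=b^C=n^{1/C}$ and $\mu_h=K^{C-h}$. Add requests so that every nonzero multiplicity is rounded up to a power of $K$. The resulting weight $w$ has total at most $kK$, and its nonzero values are among $\mu_0,\dots,\mu_C$.

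### Assigning expansions

We work in rounds $h=0,\dots,C$. A *task* in round $h$ is a triple $(\Omega,\kappa,J)$. Here $J\subseteq\Omega\subseteq X$, the points of $J$ are requested, $w(J)\le\kappa\le n^2$, and every point of $J$ has weight at most $\mu_h$. Start with the single task $(X,kK,\operatorname{supp}w)$.

If $\kappa<\mu_h$, pass the task unchanged to the next round. Otherwise apply Proposition 10 to $w\cdot1_J$ with $\mu=\mu_h$, and treat each part $P$ as follows.

1. If $J\cap P$ has no point of weight $\mu_h$, create the task $(\Omega\cap P,\ \mu_hb,\ J\cap P)$.

2. Otherwise call its unique such point $i$ the *centre*, and put $J'=(J\cap P)\setminus\{i\}$. Apply Proposition 9 to $i$ and $w\cdot1_{J'}$. Give the $\mu_h$ expansions to the $\mu_h$ requests for $i$, and call $\Omega\cap P$ their *domain*. For every type $c$ and every $T\in\mathcal P_c$, create the task
$$\big(\Omega\cap P\cap T,\ \ \kappa(T),\ \ \{j\in J'\cap T:\chi(i,j)_h=c\}\big). \tag{11}$$
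We say that this task was created *with centre $i$ and type $c$*.

Every point of $J$ that is not a centre enters exactly one new task, and its weight is at most $\mu_{h+1}$. After round $C$, every request has an expansion.

### Decoding

Consider a request for $i$ that receives its expansion in round $h$, with domain $\Omega'$. Look at the earlier rounds $h'$ in which the task containing $i$ was created with a centre $i_{h'}$ and a type $c_{h'}$. Let $E$ be the set of windows $\sigma(i_{h'},i)$ for these rounds. Then $|E|\le C$.

For a term with territory $U$, depth $\tau$ and type $c$, form a colour $\mathbf c$. Its entry in each of those rounds $h'$ is $c_{h'}$, its entry in round $h$ is $c_h=c$, and its other entries are arbitrary. The request reads $\operatorname{Rec}(\Omega'\cap U,\tau,\mathbf c,E)$ and the message bits in
$$\Omega'\cap U\cap N_{\mathbf c,E}(i). \tag{12}$$
For an untyped term, it reads only a depth-zero record for $\Omega'\cap U$.

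By Lemma 8, the request learns the parity of $x$ on $\Omega'\cap U\cap[i]_\tau$ for every term. Since $i\in\Omega'$, multiplying the expansion by $1_{\Omega'}$ shows that these parities sum to $x_i$ modulo two.

### Different requests read disjoint message bits

Put $i_h=i$. We claim that for $h'=h$, and for each earlier round $h'$ considered above, every $j$ in (12) satisfies
$$j\ne i_{h'},\qquad \chi(i_{h'},j)_{h'}=c_{h'}. \tag{13}$$
For $h'=h$ this is immediate. Otherwise let $\sigma_0=\sigma(i_{h'},i)$. Since $\sigma_0\in E$, we have $\sigma(i,j)\ne\sigma_0$.

- If $\sigma(i,j)<\sigma_0$, then $j$ first differs from $i_{h'}$ in window $\sigma(i,j)$, where $i_{h'}$ and $i$ agree. So $\chi(i_{h'},j)=\chi(i,j)=\mathbf c$.
- If $\sigma(i,j)>\sigma_0$, then $j$ first differs from $i_{h'}$ in window $\sigma_0$, where $j$ and $i$ agree. So $\chi(i_{h'},j)=\chi(i_{h'},i)$, whose $h'$-entry is $c_{h'}$ by (11).

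This proves (13).

Now take typed terms from two different requests. Consider the last round in which both requests belong to the same task. If they fall in different parts $P$, their domains are disjoint.

Otherwise their common part has a centre, since without one they would stay in the same task. In this round, each of the two terms is associated with a type and with a set containing all its message reads. If its request is for the centre, these are its own type and territory. If not, they are the type and cell of its next task.

If the two types differ, the reads are disjoint by (13). If the types agree, the two sets are different members of the list in Proposition 9(b), so the reads are again disjoint.

### Counting records

Let $\Phi_h$ be the sum of $\kappa^2$ over all distinct pairs $(\Omega,\kappa)$ that can occur in round $h$, over all request lists. Then $\Phi_0=k^2K^2$.

By Proposition 10, at most $\Phi_hb/\mu_h^2$ sets $\Omega\cap P$ can occur in round $h$. By Proposition 9, each yields at most $\mu_h^2b^{O(1)}$ sets $\Omega\cap P\cap U$. Each also contributes at most $\mu_h^2b^{O(1)}$ to $\Phi_{h+1}$. Tasks passed on unchanged contribute at most $\Phi_h$. Therefore
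$$\Phi_{h+1}\le\Phi_hb^{O(1)},$$
and at most $k^2b^{O(C)}$ sets $S=\Omega'\cap U$ can ever occur.

Form a table containing $\operatorname{Rec}(S,\tau,\mathbf c,E)$ for all these sets $S$, all $\tau$ and $\mathbf c$, and all $E$ with $|E|\le C$. The table depends only on the message and has at most $k^2b^{O(C)}$ bits.

### Making the table reads disjoint

Each request reads a bounded number of records, each of at most $b^{C+1}$ bits. So all requests together read at most $kKb^{C+2}$ table bits, counted with repetition.

Pad the table to a length $B=k^2b^{O(C)}$ that is at least this number. Encode it by Lemma 7 with $\eta=1/C$. All table reads then have disjoint recovery sets.

The codeword is the message followed by the encoded table. All recovery sets depend only on the request list. Since $b^C=n^{1/C}$ and $k\le n$, the redundancy is
$$O_C(B^{1+1/C})=O_C\big(k^2n^{O(1/C)}\big).$$
Taking $C$ large in terms of $\varepsilon$ proves Theorem 1. ∎

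## 7. Proof of Theorem 3

**Upper bound.** Use the proof of Proposition 9 with $\mu=k$ and $w=0$. No user is discarded, so we can fix the same $k$ users for every $i$. Assign distinct colours to the types.

Group $a$ stores the records of Lemma 8, with $E=\varnothing$, for all possible territories of user $a$, at all depths and colours. By (9), this takes $kb^{O(1)}$ bits. Terms of the same type read inside disjoint territories. Terms of different types read inside disjoint sets $N_{\mathbf c,\varnothing}(i)$. The code is therefore dedicated, with redundancy $k^2b^{O(1)}$. Again take $C$ large.

**Lower bound.** Let $S_{a,i}$ be the set of message positions in the $a$-th recovery set of $i$. Order $[n]$ uniformly at random. Let $I_a$ consist of those $i\notin S_{a,i}$ that come after every element of $S_{a,i}$.

A message supported on $I_a$ can be decoded from group $a$ alone, one bit at a time in this order. Hence group $a$ has at least $|I_a|$ bits. Taking expectations,
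$$r\ge\sum_i\ \sum_{a:\,i\notin S_{a,i}}\frac1{|S_{a,i}|+1}.$$
For each $i$, disjointness shows that the inner sum has at least $k-1$ terms, whose denominators total at most $n+k\le2n$. By Cauchy–Schwarz, the inner sum is at least $(k-1)^2/(2n)$. Summing over $i$ finishes the proof. ∎

## 8. Linear codes: proof of Theorem 4

Take $\mathcal E:\{0,1\}^B\to\mathbb K^D$ from Lemma 7, a prime $p\ge D$, and a set $P\subseteq\mathbb F_p^2$ with $|P|\ge n/B$. Place a block $x^{(y)}$ of $B$ message bits at each $y\in P$, padding with zeros that are not stored.

Assign distinct slopes to the $D$ coordinates of $\mathcal E$. For every coordinate $u$ and every line $\ell$ of its slope, store in binary
$$\sum_{y\in\ell\cap P}\mathcal E(x^{(y)})_u.$$
This is a systematic binary linear code with redundancy $O_\eta(pB^{1+\eta})$.

Let $\ell_u(y)$ be the line through $y$ with the slope assigned to $u$. The symbol $\mathcal E(x^{(y)})_u$ can be recovered from this line's stored sum and the other blocks on the line.

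**PIR codes.** Take $B=k$, $P=\mathbb F_p^2$ and $p=O(\sqrt{n/k}+D)$. For a bit in block $y$, choose $k$ disjoint recovery sets in $\mathcal E$. They use distinct lines through $y$, and these lines are disjoint away from $y$. This gives $k$ disjoint recovery sets in our code. The redundancy is
$$O_\eta\big(k^{1/2+\eta}\sqrt n+k^{2+2\eta}\big).$$

**Batch codes.** We may assume $n$ is large. Put $\lambda=\lceil\log n\rceil$ and $B=k\lambda$. Choose a prime $p=O(\sqrt{nD/B}+D)$ with $p\ge D$ and $p^2\ge8nD/B$. Include each point in $P$ independently with probability $1/D$. With probability $1-o(1)$, we have $|P|\ge n/B$.

Fix a point $y$ and a line $\ell$ not containing it. The lines $\ell_u(y)$ meet $\ell$ in distinct points, at most $D$ in all. The probability that at least $\lambda$ of these points lie in $P$ is at most $1/\lambda!$. There are only $n^{O(1)}$ pairs $(y,\ell)$, so we can fix a sufficiently large $P$ for which this never happens.

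Serve the requests greedily. Earlier requests have used fewer than $k|\mathbb K|$ lines. For a new request in block $y$, call $u$ *blocked* if $\ell_u(y)$ is a used line or meets a used line in $P\setminus\{y\}$.

A used line through $y$ blocks one coordinate, and any other used line blocks fewer than $\lambda$. Thus fewer than $B|\mathbb K|$ coordinates are blocked. Lemma 7 supplies a recovery set with no blocked coordinate, and its lines serve the request disjointly from all earlier requests.

The redundancy is
$$O_\eta\big(B^{1+\eta}(B^{\eta/2}\sqrt n+B^{1+\eta})\big).$$
Since $k\le\sqrt n$, taking $\eta$ small in terms of $\varepsilon$ proves both assertions. ∎
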